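# Non-negative wavefunctions and untwisted gauge theories via string nets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which string-net states can be made non-negative by a local circuit. Suppose that a circuit of bounded depth, with ancillas, turns the Levin–Wen state of a unitary fusion category $\mathcal C$ into a wavefunction with non-negative amplitudes, on arbitrarily large systems. We show that the Drinfeld center of $\mathcal C$ is then that of $\mathrm{Vec}_G$ for a finite group $G$, with trivial 3-cocycle. The converse is known. For the double semion model this proves a conjecture of Hastings. No Hamiltonian and no translation invariance are assumed.

The proof collects the effect of the circuit into morphisms of the string-net cylinder category and removes them by non-negative insertions. It follows that the Turaev–Viro theory of $\mathcal C$ has non-negative bases, and we classify the theories with this property.

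## 1 Introduction

String-net models are a natural testing ground for the question of whether the sign problem can be a property of a phase of matter. A *stoquastic* Hamiltonian, one with non-positive off-diagonal entries in a product basis, has a ground state with non-negative amplitudes. Signs can be changed by local unitary circuits, so one asks whether some state in a given circuit class is free of them.

A unitary fusion category $\mathcal C$ determines a Levin–Wen state [LW], whose anyons form the Drinfeld center $\mathcal Z(\mathcal C)$. For $\mathcal C=\mathrm{Vec}_G$ all amplitudes are $0$ or $1$. For the double semion model, $\mathcal C=\mathrm{Vec}_{\mathbb Z/2}^\omega$ with $\omega\ne1$, a loop configuration has amplitude $(-1)^{\#\text{loops}}$. Two kinds of obstruction to removing such signs are known.

- Hastings [Ha] conjectured that no local circuit makes the double semion wavefunction non-negative. He proved a weaker statement, for commuting stoquastic Hamiltonians that satisfy the condition TQO-2.
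- Smith, Golan and Ringel [SGR] argued that the topological spins of a stoquastic model form complete sets of roots of unity. Seo et al. [Se] gave a related criterion in terms of Gauss sums. These are necessary conditions on genus-one data, derived by physical arguments.

We address two questions left open by these results.

**Question 1:** What does one non-negative wavefunction imply for the associated topological field theory?

Say that $\mathcal C$ *admits non-negative wavefunctions* if circuits of fixed range make its Levin–Wen state non-negative on arbitrarily large systems (Definition 2.1). The answer is Theorem 4.2:

**Theorem.** If $\mathcal C$ admits non-negative wavefunctions, then the state spaces of its Turaev–Viro theory have orthonormal bases in which every bordism is a scalar multiple of a non-negative tensor.

**Question 2:** Which categories admit non-negative wavefunctions?

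Theorem 5.5 gives the complete list:

**Theorem.** A unitary fusion category $\mathcal C$ admits non-negative wavefunctions if and only if $\mathcal Z(\mathcal C)\simeq\mathcal Z(\mathrm{Vec}_G)$ for some finite group $G$.

In particular, Hastings' conjecture holds.

Our argument has a parallel in work of Fuchs, Schweigert and Yang [FSY]. They compare two colorings of string nets by trading 2-cells for graphs. The difference between the colorings then survives only on collars, as a half-converted cylinder in the idempotent-completed cylinder category. The effect of a circuit is similarly confined to morphisms of the cylinder category.

Specifically, we glue copies of the wavefunction according to a triangulated 3-manifold. For fixed-point states such replica networks are known to compute topological invariants [SSB, DGP]. A circuit cancels on the triangles but leaves a morphism of the cylinder category along each edge. These morphisms can spoil the invariant, as in spurious topological entanglement entropy [ZH].

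Undoing the gates near one point of an edge, as in [KLLRS], repairs the invariant. However, it introduces signs. We therefore add only a small multiple of this operation to the all-ones tensor, and repeat the resulting non-negative insertion many times. Hölder's inequality and a coupling argument of Doeblin type show that the small term decides the outcome.

To our knowledge both theorems are new, although we have not been able to compare them with the most recent preprints on the sign problem.

Section 2 fixes the setting. Section 3 evaluates the replica networks, and Section 4 extracts non-negative bases from them. The classification is carried out in Section 5.

## 2 A reminder about string-net states

Let $\mathcal C$ be a unitary fusion category, with simple objects $x$ of dimensions $d_x>0$. Put $X=\bigoplus_x x$, $D=\sum_x d_x^2$ and $\mathcal Z=\mathcal Z(\mathcal C)$. The category $\mathcal Z$ is unitary and modular, of dimension $D^2$.

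The *cylinder category* has as objects circles with $\mathcal C$-labeled points, and as morphisms string nets on the cylinder. Its idempotent completion is $\mathcal Z$ [Ki]. The unit object $\mathbf 1$ is the empty circle with the idempotent
$$\Omega=D^{-1}\sum_x d_x\,[x],$$
where $[x]$ is an $x$-labeled loop around the cylinder. We regard a morphism $E\to E'$ as a linear map $\bigoplus_a\mathrm{Hom}(a,E)\to\bigoplus_a\mathrm{Hom}(a,E')$, where $a$ runs over the simple objects of $\mathcal Z$.

Strands slide across $\Omega$. Hence a closed net on a sphere with holes, with $\Omega$ around each hole, is a scalar multiple of the net that consists of these copies of $\Omega$ alone.

Let $M$ be a closed oriented triangulated 3-manifold. The boundary of a regular neighborhood of its 1-skeleton consists of a tube for each edge and a sphere with holes for each vertex. The triangles cut this surface into four-holed spheres, one for each tetrahedron.

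Given a net on this surface, cut it along the triangles and close the holes by dual bases of $\mathrm{Hom}(Y,\mathbf 1)$ and $\mathrm{Hom}(\mathbf 1,Y)$, where $Y$ is the product of the cut strands. Evaluate on each sphere, multiply, and sum over the bases. Morphisms can be moved through a pair of dual bases, so this defines a linear functional $\langle-\rangle$ on the string-net space. The state sum of [BW] says that
$$\langle\,\Omega\text{ around every tube}\,\rangle=D^{\#\text{vertices}-\#\text{edges}}\,Z(M),\tag{2.1}$$
where $Z(M)$ is the Turaev–Viro invariant. It equals the invariant of the Reshetikhin–Turaev theory of $\mathcal Z$ [TV], which is a unitary TQFT without anomaly [Tu]. We write $V(\Sigma)$ for its state spaces and $Z(M)$ also for its bordism tensors.

Now take a trivalent graph on $S^2$ that contains a large patch of the honeycomb lattice. We call its vertices *sites* and its edges *links*. A site carries the space $\mathrm{Hom}(\mathbf 1,X^{\otimes3})$, with duals according to the link orientations and with the trace inner product. The amplitudes of the *Levin–Wen state* $\psi_{\mathcal C}$ are the evaluations of the labeled graph, with weight $d_x^{1/2}$ on a link labeled $x$.

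Let $F$ be a *lattice disc*, that is, a connected subgraph filling a topological disc. Let $q$ be its number of plaquettes and $Y_F$ the product of its outgoing legs. A basis labeling $f$ of $F$ evaluates to $\mathrm{ev}(f)\in\mathrm{Hom}(Y_F,\mathbf 1)$, and
$$\mathrm{Hom}(\mathbf 1,Y_F)\ni\varphi\longmapsto D^{-q/2}\sum_f(\mathrm{ev}(f)\circ\varphi)\,|f\rangle\quad\text{is an isometry.}\tag{2.2}$$
Indeed, summing over a link of a spanning tree is the completeness relation, and each remaining link contributes $\sum_x d_x^2$. In particular, the normalized reduced state in the patch does not depend on the rest of the graph.

We allow an ancilla in the state $|0\rangle$ at each site, and keep the notation $\psi_{\mathcal C}$. A unitary circuit has *range* $r$ if every time-ordered chain of overlapping gates has diameter at most $r$. Any circuit of bounded depth with gates of bounded diameter has bounded range.

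**Definition 2.1.** The category $\mathcal C$ *admits non-negative wavefunctions* if there are $d$ and $r$ such that, for arbitrarily large boxes $\Lambda$ in the honeycomb lattice, there exist

- ancillas, with all site dimensions at most $d$, and a circuit $U$ of range $r$;
- an orthonormal basis for each site of $\Lambda$;
- a vector $\Psi\in\mathcal H_\Lambda\otimes\mathbb C^N$, for some $N$, that has non-negative coordinates and the same reduced state on $\Lambda$ as $U\psi_{\mathcal C}$.

The factor $\mathbb C^N$ stands for the rest of the system. The definition therefore covers ground states on spheres and on tori, and arbitrary boundary conditions.

## 3 Replica networks as Turaev–Viro invariants

In Sections 3 and 4 we assume that $\mathcal C$ admits non-negative wavefunctions, with $r$ large compared with the lattice spacing. The word *bounded* and the positive constants $c,C$ refer to bounds that depend only on $\mathcal C$, $d$, $r$ and the triangulation at hand. They do not depend on $U$, on $\Psi$, or on the parameter $n$ below.

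### 3.1 Non-negative networks

Fix a smooth planar drawing of the 1-skeleton of a tetrahedron, with angles of $120^\circ$. Given $n$, dilate it by a large constant multiple of $nr$, approximate it by paths in the dual lattice, and place it deep inside a box $\Lambda$ as in Definition 2.1. We call its vertices *junctions*, its edges *borders*, and the four complementary regions *faces*. The outer face includes $\mathbb C^N$.

Mark the junctions and $n$ equally spaced points on each border. The *disc* $B_p$ consists of the sites within distance $20r$ of a marked point $p$. Consecutive discs are at bounded distance, but far apart compared with their radius.

Color the junctions $0,1,2,3$. A *colored triangulation* of an oriented 3-manifold is one whose vertices are colored so that each tetrahedron has all four colors. A tetrahedron is *black* if the order of its colors agrees with the orientation, and *white* otherwise. Around an edge, $2k$ tetrahedra alternate between black and white.

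For a closed colored $M$, take one copy of $\Psi=\overline\Psi$ for each tetrahedron and contract as follows.

- For each triangle, identify and sum the labels of the corresponding face in the two adjacent copies, omitting the discs.
- For each edge and each of the $n$ points $p$ on its border, contract the $2k$ labels of $B_p$ with a tensor $x_p$, defined below.
- For each vertex $v$, contract the labels of the junction disc in all tetrahedra at $v$ with a tensor $t_v$, which we leave arbitrary.

Call the result $N_n(M;t)$.

A linear map $Y\colon\mathcal H_{B_p}\to H'\otimes H''$ gives matrices $Y_s=Y|s\rangle$ and a *ring tensor*
$$(s_1,\dots,s_{2k})\longmapsto\mathrm{Tr}\big(Y_{s_1}Y_{s_2}^\dagger\cdots Y_{s_{2k-1}}Y_{s_{2k}}^\dagger\big).$$
Inserting it amounts to applying $Y$ in the black copies and $\overline Y$ in the white ones, and contracting $H'$ and $H''$ together with the two adjacent faces. The all-ones tensor $J$ is the ring tensor with $Y_s=1$.

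For a set $S$ of sites, let $U_S$ be the subcircuit formed by the past light cone of $S$. It is supported within distance $r$ of $S$, and $U=U'U_S$ with $U'$ acting outside $S$. Let $S_0$ be the $r$-neighborhood of the borders. The *window* $O_p$ is the part of $S_0$ within distance $10r$ of $p$. Write
$$U=U_0'U_{S_0},\qquad U_{S_0}=V_p\,U_{S_0\setminus O_p}.$$
Choose a link that crosses the border at $p$. Let $g_p$ be the one-site operator that changes its weight from $d_x^{1/2}$ to $d_x^{1/(2k)}$. The *cutting operator*
$$\kappa_p=U_0'\,g_pV_p^{-1}\,U_0'^{-1}$$
is bounded and supported in $B_p$. Divide its output sites between the two faces, and let $K_p$ be its ring tensor. The entrywise conjugate $\overline{K_p}$ is the ring tensor of $\overline{\kappa_p}$. We set
$$x_p=J+\varepsilon\,(K_p+\overline{K_p}).\tag{3.1}$$

At a junction we define $\kappa_p$ in the same way, reweighting one link on each of the three borders according to the valence of the corresponding edge. Applying it in all tetrahedra at a vertex $v$, conjugated in the white ones, and contracting the outputs with the faces defines a bounded tensor $K_v$.

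**Lemma 3.1.** There is $\varepsilon>0$, depending only on $\mathcal C,d,r,k$, with the following property. If the ring is divided into mirror halves along two opposite triangles, then $x_p=\sum_j y_j\otimes y_j$ with non-negative tensors $y_j$. In particular $x_p\ge0$.

*Proof.* As a matrix between the labels $s,s'$ of the two halves, $K_p$ has the form $\mathrm{Tr}(h(s)h(s')^\dagger)$. So $K_p+\overline{K_p}$ is a real positive semidefinite matrix of bounded size and norm. Write it as $\sum_{j=1}^m f_j\otimes f_j$, with $m$ and the real vectors $f_j$ bounded. Then
$$x_p=\frac1{2m}\sum_{j,\pm}\big(1\pm\sqrt{\varepsilon m}\,f_j\big)^{\otimes2},$$
and each factor is non-negative for small $\varepsilon$. ∎

We fix such an $\varepsilon$ for each $k$. Reversing the orientation exchanges $K_p$ and $\overline{K_p}$, and so leaves $x_p$ unchanged.

### 3.2 Networks are string nets

Expand all the tensors (3.1). A term assigns a letter $J$, $K$ or $\overline K$ to each edge and each point on its border. A disc with letter $K$ is called *cut*. For the junctions we treat two cases. Either none is cut and $t$ is arbitrary, in which case we expand $t$ in coordinate tensors, or all are cut and $t_v=K_v$.

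Consider a black tetrahedron. We may replace $\Psi$ by a positive multiple of $U\psi_{\mathcal C}$, because the two differ by a partial isometry outside $\Lambda$, which cancels across the outer face. Let $S^+$ be the union of $S_0$ and the uncut discs, and let $S$ be $S^+$ without the windows of the cut discs. Write $U=U'U_{S^+}$. Near a cut disc $U'$ agrees with $U_0'$, so
$$\Big(\prod_{p\text{ cut}}\kappa_p\Big)U\psi_{\mathcal C}=U'\,U_S\Big(\prod_{p\text{ cut}}g_p\Big)\psi_{\mathcal C}.$$
Each gate of $U'$ lies in a single face and avoids the uncut discs. The gates in a given face depend only on the letters along its boundary, which are shared with the adjacent white tetrahedron. Hence $U'$ cancels.

Let $R$ be the $r$-neighborhood of $S$, so that $U_S$ acts in $R$. It is a ribbon with a gap at each cut disc. Midway between consecutive discs choose a transversal *section* of $R$. Enlarge $R$ slightly, in a way that depends locally on the letters, so that its components between sections and the parts of the faces outside $R$ are lattice discs.

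By (2.2), the part of a face outside $R$ is a multiple of an isometry, and this isometry also cancels. The multiples give a factor $c_n>0$ for each tetrahedron and a positive factor for each cut disc. The latter is bounded above and below, and we absorb it into the piece at that disc.

What remains is a string net along $R$ whose legs run into the faces, where they are closed by dual bases. The Hilbert spaces of the sites of $R$, and the outputs of the maps $Y$, are attached to these legs as multiples of the unit object. A white tetrahedron carries the adjoint net. The term under consideration is therefore a value of the functional $\langle-\rangle$ of Section 2.

It remains to split $U_S$ along the ribbon. For a section $\sigma$, let $W_\sigma$ consist of the gates of $U_S$ that cross $\sigma$, together with their future light cone. Then $U_S$ is a product of unitaries inside the pieces between sections, followed by $\prod_\sigma W_\sigma$. The $W_\sigma$ avoid the discs and do not depend on the letters.

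Orient the borders and assign $W_\sigma$ to the piece that follows $\sigma$. The sites on which it acts in the preceding piece are passed across $\sigma$ together with the lattice links. Each piece is now a bounded coupon.

Around an edge, the $2k$ coupons at the point $p\in\{1,\dots,n\}$ with letter $y$ form a bounded morphism
$$T_p(y)\colon E_{p-1}\to E_p$$
of the cylinder category. The objects $E_p$ belong to a finite list, and we fix norms on the associated spaces. Summing over the letters gives
$$N_n(M;t)=c_n^{\#\text{tetrahedra}}\,\big\langle\,\Theta_e\text{ on the tubes},\ \tau_v(t_v)\text{ on the spheres}\,\big\rangle.\tag{3.2}$$
Here $\tau_v$ is bounded and linear, and $\Theta_e$ is the ordered product of the morphisms $T_p(J)+\varepsilon T_p(K)+\varepsilon T_p(\overline K)$.

No strand runs along the tube through a gap. The reweighted links in the gap close up to the loop $\sum_x d_x[x]=D\,\Omega$. Consequently
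$$T_p(K)=\rho_p\lambda_p,\qquad\lambda_p\colon E_{p-1}\to\mathbf 1,\quad\rho_p\colon\mathbf 1\to E_p,\tag{3.3}$$
where $\lambda_p$ and $\rho_p$ come from the two halves of the piece.

In the same way, cut junctions leave the vertex spheres empty and end each tube with bounded morphisms $\rho_0\colon\mathbf 1\to E_0$ and $\lambda_{n+1}\colon E_n\to\mathbf 1$. Put $w_e=\lambda_{n+1}\Theta_e\rho_0\in\mathbb C$. By (2.1),
$$N_n(M;K)=\mathcal N_n(M)\,Z(M),\qquad\mathcal N_n(M):=c_n^{\#\text{tetrahedra}}\,D^{\#\text{vertices}}\prod_e\frac{w_e}{D}.\tag{3.4}$$

### 3.3 Long edges carry only the vacuum

For $0\le i<j\le n+1$ and a word $y=(y_{i+1},\dots,y_{j-1})$, possibly empty, put
$$T(y)=T_{j-1}(y_{j-1})\cdots T_{i+1}(y_{i+1}),\qquad w(y)=\lambda_j\,T(y)\,\rho_i.$$
The next estimate says that no part of $T(y)$ grows faster than its vacuum amplitude.

**Lemma 3.2.** We have $w(y)\ge0$ and $\|T(y)\|\le C\,w(y)$, with $C$ independent of the word and its length.

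*Proof.* Consider a coupon $A$ with two *long* legs $Y,Y'$ of arbitrary size, one in each face, and with further *short* legs of bounded total size. Decompose $Y=\bigoplus_x x\otimes H_x$ unitarily, and likewise $Y'$. Then
$$A=\sum_\alpha A_\alpha\otimes\beta_\alpha.$$
Here $\beta_\alpha$ runs through a fixed finite basis of coupons whose long legs are simple, and $A_\alpha$ is a matrix between multiplicity spaces. Let $|A|=\max_\alpha\|A_\alpha\|_{2k}$, using the Schatten norm. This quantity has two properties.

1. Composing short legs with a bounded morphism increases $|A|$ by at most a bounded factor.
2. Merging a short leg $Y_0$ into an adjacent long leg changes $|A|$ by at most a bounded factor, in either direction.

The first is clear. For the second, use the orthogonal decomposition $\mathrm{Hom}(x,Y_0\otimes Y)=\bigoplus_{x'}\mathrm{Hom}(x,Y_0\otimes x')\otimes H_{x'}$. The new matrices consist of boundedly many blocks, which are related to the $A_\alpha$ by a fixed invertible linear map.

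Now let $A$ be the coupon of the whole stretch $y$ in one black tetrahedron, without the unitaries $W_\sigma$ at its two end sections. Its short legs are the lattice links through those sections. The coupon $A'$ whose ring is $T(y)$ arises from $A$ by operations 1 and 2. Expanding the ring writes $T(y)$ as a combination of boundedly many fixed morphisms, with coefficients $\mathrm{Tr}(A'_{\alpha_1}A'^{\dagger}_{\alpha_2}\cdots A'^{\dagger}_{\alpha_{2k}})$. Hölder's inequality gives
$$\|T(y)\|\le C\,|A|^{2k}.$$

Let $\tilde A$ be the coupon obtained by adding the end unitaries and the two half-pieces that define $\rho_i$ and $\lambda_j$. It has only long legs, so $\tilde A=\sum_x\tilde A_x\otimes\mathrm{coev}_x$. Up to a positive factor that is bounded above and below,
$$w(y)=\sum_x d_x\,\|\tilde A_x\|_{2k}^{2k}.$$

It thus suffices to show $|A|\le C|\tilde A|$. Make the legs and sites near the two ends short. Invert the end unitaries $W_\sigma$ and the unitaries inside the two half-pieces. Each half-piece is then a lattice disc with its original Levin–Wen amplitudes.

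By (2.2), a bounded functional on the sites of such a disc turns it into any prescribed coupon with the same legs. Choose coupons that fuse the links through the section into one simple leg, and project all other added legs to $\mathbf 1$. Summing over a resolution of the identity on those links recovers $A$. Only operations 1 and 2 were used. ∎

**Lemma 3.3.** We have $w_e>0$, $\|\Theta_e\|\le Cw_e$, and
$$\Big\|\Theta_e-\frac{\Theta_e\rho_0\,\lambda_{n+1}\Theta_e}{w_e}\Big\|\le C(1-c)^n\,w_e.$$

*Proof.* For a word $y$ of length $n$, let $|y|$ be its number of letters other than $J$. Then $\Theta_e=\sum_y\varepsilon^{|y|}T(y)$ and $w_e=\sum_y\varepsilon^{|y|}w(y)$. Lemma 3.2 gives the bound on $\|\Theta_e\|$. Applied to empty words, it gives $w(K\cdots K)>0$. Hence $w_e>0$, and $\varepsilon^{|y|}w(y)/w_e$ is a probability distribution on words.

Fix all letters except the one at $p$. Let $P$ and $Q$ be the products of the morphisms before and after $p$. For any letter at $p$ we have $w(y)\le C\|P\|\|Q\|$. For the letter $K$, equation (3.3) and Lemma 3.2 give
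$$w(y)=(\lambda_{n+1}Q\rho_p)(\lambda_pP\rho_0)\ge c\,\|P\|\|Q\|.$$
So the conditional probability of $K$ at $p$ is bounded below. Two independent words therefore have no common $K$-position with probability at most $(1-c)^n$.

Take a vector $u$ and a covector $\phi$, both of norm one. Expand
$$\phi(\Theta_eu)\cdot\lambda_{n+1}\Theta_e\rho_0-\phi(\Theta_e\rho_0)\cdot\lambda_{n+1}\Theta_eu$$
as a sum over pairs of words. For a pair with a common $K$, exchange the initial segments preceding the first one. This is an involution that preserves the power of $\varepsilon$. By (3.3) it matches the terms of the first product with those of the second, so these pairs cancel.

By Lemma 3.2, the remaining pairs contribute at most $C(1-c)^nw_e^2$. Dividing by $w_e$ proves the claim. ∎

This leads to the asymptotic evaluation of the networks.

**Theorem 3.4.** For large $n$ there are bounded linear functionals $\nu_v$, depending only on $n$ and the colored oriented star of $v$, such that for every closed colored $M$ and bounded tensors $t_v$,
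$$\frac{N_n(M;t)}{\mathcal N_n(M)}=Z(M)\prod_v\nu_v(t_v)+o(1)\qquad(n\to\infty).\tag{3.5}$$
They satisfy $\nu_v(K_v)=1$. For the mirror star $\bar v$ they satisfy $\nu_{\bar v}(\bar t)=\overline{\nu_v(t)}+o(1)$.

*Proof.* The bracket in (3.2) is a bounded multilinear form. By Lemma 3.3 we may replace each $\Theta_e/w_e$ by the composite of the bounded morphisms $\lambda_{n+1}\Theta_e/w_e$ and $\Theta_e\rho_0/w_e$, with error $o(1)$.

Each tube now carries $\Omega$ in its middle, crossed by no strand. So each vertex sphere, with the adjoining half-tubes, evaluates to a scalar $\nu_v(t_v)$. Equation (2.1) gives (3.5).

Comparison with (3.4) shows that $\prod_v\nu_v(K_v)\to1$ whenever $Z(M)\ne0$. Every star occurs in a colored triangulation of $S^3$, namely its double. Hence each $|\nu_v(K_v)|$ is bounded below, and dividing $\nu_v$ by $\nu_v(K_v)$ preserves (3.5).

Finally, reversing the orientation and conjugating $t$ conjugates $N_n$. Apply this to the same triangulation of $S^3$, with $t$ at $v$ and cutting tensors at all other vertices, to obtain the last assertion. ∎

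## 4 Non-negative bases

### 4.1 Limits of non-negative tensors

By a *tensor* on Hilbert spaces $V_1,\dots,V_m$ we mean an element of a tensor product of copies of the $V_i$ and $\overline{V_i}$. A *closed contraction* of a family of tensors pairs all indices in a product of its members and their conjugates, each $V_i$ with a $\overline{V_i}$.

**Lemma 4.1.** Let $\{A\}$ be a finite family of tensors on finite-dimensional Hilbert spaces $V_i$ that includes their identity operators. Suppose there are non-negative tensors $A_n$ of the same types on spaces $\mathbb C^{\mathcal X_{i,n}}$, such that every closed contraction of the $A_n$ converges to the corresponding contraction of the $A$. Then the $V_i$ have orthonormal bases in which all $A$ are non-negative.

*Proof.* We omit the index $i$ and use Hilbert–Schmidt norms. Let $I_n$ correspond to the identity. The squared norms of $I_n-I_n^\dagger$, $I_n^2-I_n$ and $I_n$ are combinations of closed contractions, so they tend to $0$, $0$ and $\dim V$. Hence $\|I_n-L_nL_n^\dagger\|\to0$ for some isometries $L_n\colon V\to\mathbb C^{\mathcal X_n}$.

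For the same reason, applying $I_n$ to all indices changes $A_n$ by $o(1)$. Along a subsequence, $A_n$ is therefore within $o(1)$ of the image under $L_n$ of a fixed tensor $A'$ on $V$.

Contractions in which no tensor is paired with itself are continuous in the norm, uniformly in the dimension. Self-pairings can be avoided by inserting identities. Thus $\{A'\}$ and $\{A\}$ have the same closed contractions. These span the polynomial invariants of the unitary group, which separate its orbits. After changing $L_n$ by a unitary we have $A'=A$.

Put $u_x=L_n^\dagger|x\rangle$. Consider the measure $\mu_n=\sum_x\|u_x\|^2\,\delta_{u_x/\|u_x\|}$ on the unit sphere of $V$. It satisfies $\int uu^\dagger\,d\mu_n=1$. Non-negativity of $A_n$ gives
$$\int\mathrm{dist}\big(\langle u_1\otimes\cdots\otimes\bar u_l,A\rangle,\ \mathbb R_{\ge0}\big)^2\,d\mu_n^{\otimes l}\longrightarrow0,$$
with bars in the conjugate slots. Let $\mu$ be a weak limit point. All these coefficients are non-negative on its support. In particular $\langle u,u'\rangle\ge0$ there.

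We show that the support is an orthonormal basis. Since $\langle u,u''\rangle=\int\langle u,u'\rangle\langle u',u''\rangle\,d\mu(u')$, non-orthogonality is an equivalence relation on it. The classes span mutually orthogonal subspaces whose sum is $V$.

On one class, $\langle u,u'\rangle$ is the strictly positive kernel of an orthogonal projection $\Pi$ of $L^2(\mu)$. If $\Pi$ had rank at least two, its range would contain a real function $f$ taking both signs. Then $\Pi|f|>|f|$ everywhere on the class, which is impossible for a projection. So each class spans a line, and positivity makes it a single vector. ∎

### 4.2 Bordisms are non-negative tensors

Fix a connected surface $\Sigma_g$ of each genus, and parametrize the boundary components of bordisms by these surfaces.

**Theorem 4.2.** If $\mathcal C$ admits non-negative wavefunctions, then the spaces $V(\Sigma_g)$ have orthonormal bases in which $Z(M)$ is a scalar multiple of a non-negative tensor for every bordism $M$.

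*Proof.* Each $M$ imposes a closed condition on the compact space of choices of bases. It therefore suffices to treat a finite family of bordisms. We include the cylinders over the surfaces that occur.

Choose a triangulated collar of each $\Sigma_g$, and triangulate each bordism so that it has these collars. Subdivide barycentrically and color the vertices by dimension. The stars of boundary simplices are then independent of the bordism.

Form the network of Section 3.1 on $M$, with the following changes.

- On a boundary triangle, leave the labels of the face open.
- At each marked point of a boundary edge, insert the half-ring tensor $y_j$ of Lemma 3.1 and leave $j$ open.
- At a boundary vertex, leave the labels of the junction discs open.
- At an interior vertex, take for $t_v$ a coordinate tensor with $|\nu_v(t_v)|\ge c$. One exists because $K_v$ is bounded and $\nu_v(K_v)=1$.

This gives a non-negative tensor $A_n(M)$ with one index for each boundary component. Its conjugate is the network of the mirror image of $M$.

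A closed contraction of such tensors is the network $N_n$ of the glued manifold. At a vertex on a seam, its tensor is the identity matrix $1_v$ between the labels on the two sides. Pass to a subsequence along which the limits
$$\alpha_M=\lim\prod_{v\text{ interior}}\nu_v(t_v)\ne0,\qquad\gamma_g=\lim\prod_{v\in\Sigma_g}\nu_v(1_v)$$
exist. The mirror image of $M$ has the limit $\overline{\alpha_M}$.

We claim that $\gamma_g>0$. Let $\xi$ be the open network of a genus-$g$ handlebody with cutting tensors at its interior vertices, and let $M'$ be the double of this handlebody. With $1_v$ on the seam, the network of $M'$ equals $\|\xi\|^2$. With $K_v$ on the seam, it equals $\langle\xi,Q\xi\rangle$ for a bounded operator $Q$. By (3.4) and (3.5), $\gamma_gZ(M')$ is real and at least $c\,Z(M')$. Since $Z(M')=D^{g-1}$, the claim follows.

The number $\mathcal N_n$ is a product of positive factors attached to simplices. Divide $A_n(M)$ by the factors of its interior simplices, by the square roots of those of its boundary simplices, and by $\gamma_g^{1/2}$ for each boundary component. By Theorem 3.4, all closed contractions now converge to those of the tensors $\alpha_MZ(M)$.

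For a cylinder, $\alpha_M\dim V(\Sigma_g)$ is a limit of traces of non-negative matrices. So $\alpha_M>0$, and we can rescale it to $1$. Lemma 4.1 now applies. ∎

## 5 A gauge-theoretic description of non-negative theories

In this section we assume the conclusion of Theorem 4.2. The words *diagonal*, *support* and *coordinate* refer to its bases. The outcome is reminiscent of the classification of Hopf algebras with positive bases [LYZ], which we do not use.

We recall two standard features of the Reshetikhin–Turaev theory [Tu]. First, let $H$ be a handlebody with meridians $m_1,\dots,m_g$. Then $V(\partial H)$ is the skein space of $\mathcal Z$-colored ribbon graphs in $H$. It is the orthogonal sum of the *blocks*
$$\mathrm{Hom}(\mathbf 1,a_1\otimes\bar a_1\otimes\cdots\otimes a_g\otimes\bar a_g).$$
The vector $Z(H)$ is the empty graph, of squared norm $D^{g-1}$. The curve operator $W_b(m_i)$ acts on a block by $S_{ba_i}/S_{\mathbf 1a_i}$, where $S$ is the unitary modular matrix.

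Second, let $P\subset\Sigma$ be a connected subsurface with non-empty boundary. The space $\mathcal A(P)=V(\partial(P\times I))$ is an algebra under stacking, with unit $Z(P\times I)$. It acts on $V(\Sigma)$ through the bordism obtained by removing a thickened copy of $P$ from the interior of $\Sigma\times I$. If $P$ is $\partial H$ cut along the meridians, the gluing axiom shows that it acts as the direct sum of the full matrix algebras of the blocks.

### 5.1 Diagonal Wilson lines form a maximal symmetric subcategory

Let $\mathcal D(H)\subset V(\partial H)$ be the span of the basis vectors in the support of $Z(H)$.

**Lemma 5.1.** The algebra $\mathcal A(P)$ has a basis that acts on $V(\Sigma)$ by non-negative matrices. The elements of $\mathcal D(P\times I)$ act diagonally.

*Proof.* Multiply the basis of $\mathcal A(P)$ by a common phase so that the unit has non-negative coordinates. The basis vectors act by non-negative matrices times a common phase. The unit acts as the identity, so this phase is $1$. Non-negative matrices that occur with positive coefficients in a sum equal to the identity are diagonal. ∎

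**Proposition 5.2.** There is a symmetric fusion subcategory $\mathcal E\subset\mathcal Z$ of dimension $D$, equal to its own centralizer, with the following properties. For $b\in\mathcal E$ all curve operators $W_b(\gamma)$ are diagonal. For every handlebody, $\mathcal D(H)$ is the span of the $\mathcal E$-colored graphs.

*Proof.* Let $P$ be $\partial H$ cut along the meridians. A collar of $P$ lies in a ball in $H$, so $Z(H)$ is an eigenvector of $\mathcal A(P)$. A non-negative matrix preserves the support of a non-negative eigenvector. By Lemma 5.1, $\mathcal A(P)$ therefore preserves $\mathcal D(H)$, which is thus a sum of blocks.

For a solid torus this says that $\mathcal D(H)$ is spanned by a set $\mathcal E$ of simple objects containing $\mathbf 1$. Their curve operators are diagonal by Lemma 5.1. In particular the longitudinal ones preserve $\mathcal D(H)$. So $\mathcal E$ is closed under fusion and defines a fusion subcategory.

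For $b\in\mathcal E$, the diagonal operator $W_b(m_i)$ multiplies $Z(H)$ by $d_b$. It therefore acts by $d_b$ on all of $\mathcal D(H)$. By Müger's criterion [Mü], every color $a_i$ that occurs in $\mathcal D(H)$ centralizes $\mathcal E$. For $g=1$ this shows that $\mathcal E$ is symmetric.

Take the two solid tori of a Heegaard splitting of $S^3$. The projections onto their subspaces $\mathcal D$ are coordinate projections, so their product has norm $0$ or $1$. This norm is that of the matrix $(S_{ab})_{a,b\in\mathcal E}=(d_ad_b/D)$, namely $\dim\mathcal E/D$. Hence $\dim\mathcal E=D$. The centralizer of $\mathcal E$ has dimension $D^2/\dim\mathcal E$ [Mü], so it equals $\mathcal E$.

Thus $\mathcal D(H)$ contains only blocks with all $a_i\in\mathcal E$. It contains each of them, because applying the diagonal operators $W_{a_i}$ along $g$ disjoint longitudes to $Z(H)$ gives a non-zero vector in that block. ∎

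### 5.2 Partition functions count homomorphisms

By Deligne's theorem [De], $\mathcal E\simeq\mathrm{Rep}(G,z)$. Here $|G|=D$, the element $z\in G$ is central with $z^2=1$, and the usual symmetry is changed by a sign on pairs of $z$-odd representations. We write $\chi_\pi$ for the character of $\pi$.

These signs can be removed with a spin structure, as in [Ba]. In a spin 3-manifold, the odd edges of an $\mathcal E$-colored graph form a framed 1-cycle, with a class $s\in\Omega_1^{\rm spin}=\mathbb Z/2$. In a diagram in $S^3$, $s$ is the parity of the number of crossings of odd edges. So multiplication by $(-1)^s$ converts the skein relations of $\mathcal E$ into those of $\mathrm{Rep}(G)$.

An $\mathcal E$-colored graph thereby defines a conjugation-invariant function of a homomorphism $f\colon\pi_1\to G$. Disjoint unions give products, and a knot $\gamma$ colored by $\pi$ gives $\chi_\pi(f(\gamma)z^{s(\gamma)})$. By the Peter–Weyl theorem, $\mathcal D(H)$ is identified with all invariant functions on $\mathrm{Hom}(\pi_1H,G)=G^g$. The coefficient of the empty graph is the average of the function.

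**Proposition 5.3.** For a closed connected spin 3-manifold $M$ there is a phase $\zeta_M$ such that, for every framed link $L$ with components $\gamma_j$ colored by $\pi_j\in\mathcal E$,
$$Z(M;L)=\frac{\zeta_M}{|G|}\sum_{f\colon\pi_1M\to G}\ \prod_j\chi_{\pi_j}\big(f(\gamma_j)z^{s(\gamma_j)}\big).\tag{5.1}$$

*Proof.* Write a handlebody $H$ as $P\times I$. By Lemma 5.1, pointwise multiplication on $\mathcal D(H)$ is diagonal. Hence the basis vectors in $\mathcal D(H)$ are multiples of the indicator functions $\delta_\eta$ of the conjugation orbits $\eta\subset G^g$. We have $Z(H)=\sum_\eta\delta_\eta$ and
$$\|\delta_\eta\|^2=\langle Z(H),\delta_\eta\rangle=D^{g-1}\frac{|\eta|}{|G|^g}=\frac{|\eta|}{|G|}.$$

Choose a Heegaard splitting $M=H\cup_\Sigma\overline{H'}$ with $L\subset H$. By Proposition 5.2, $\mathcal D(H')$ is the subspace on which $W_\pi(m')=d_\pi$ for all $\pi\in\mathcal E$ and all meridians $m'$ of $H'$. These curves bound discs, so $s(m')=0$. Thus $\delta_\eta$ lies in $\mathcal D(H')$ exactly when $\eta$ factors through $\pi_1M$. Otherwise it is orthogonal to $Z(H')$.

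In the first case $\delta_\eta$ is proportional to an indicator function $\delta_{\eta'}$ for $H'$. The $\mathcal E$-colored graphs in $\Sigma\times I$ act on this line by evaluation at $\eta$, and also by evaluation at $\eta'$. They give all invariant functions on $\mathrm{Hom}(\pi_1\Sigma,G)$. So the two orbits agree on $\pi_1\Sigma$, and $|\eta|=|\eta'|$.

Therefore $\langle Z(H'),\delta_\eta\rangle$ has modulus $|\eta|/|G|$. Its phase does not depend on $\eta$, since $Z(H)$ and $Z(H')$ are multiples of non-negative vectors. Summing over $\eta$ gives (5.1). ∎

### 5.3 The center is an untwisted double

The subcategory $\mathcal E$ may contain fermions. They can be traded for bosons.

**Lemma 5.4.** The category $\mathcal Z$ contains a Tannakian subcategory $\mathrm{Rep}(G^+)$ that is equivalent to $\mathrm{Rep}(G)$ as a fusion category.

*Proof.* We may assume $z\ne1$. Let $\alpha,\beta$ be the standard curves on the torus. Let $|a\rangle$ be the basis of $V(T^2)$ given by the solid torus $H_\alpha$ with meridian $\alpha$. For a conjugacy class $\mathcal O\subset G$, the operator
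$$Q_{\mathcal O}(\gamma)=\frac{|\mathcal O|}{|G|}\sum_\pi\overline{\chi_\pi(\mathcal O)}\,W_\pi(\gamma)$$
is a coordinate projection. Let $V_z$ be the range of $Q_{\{z\}}(\alpha)$. It is spanned by those $|a\rangle$ on which $W_\pi(\alpha)=\chi_\pi(z)$ for all $\pi$. By unitarity, the double braiding of such an $a$ with a simple $\pi$ is the scalar $\chi_\pi(z)/d_\pi=\pm1$.

*A distinguished boson.* The vector $Q_{\{z\}}(\alpha)Z(H_\beta)$ is an indicator function in $\mathcal D(H_\beta)$, hence a multiple of a single basis vector. It also equals $\sum_{|a\rangle\in V_z}(d_a/D)|a\rangle$. So it is cyclic in $V_z$ for the algebra of curve operators along $\alpha$.

Let $B$ be the sum of the non-negative basis of this algebra given by Lemma 5.1. Cyclicity makes $B+B^\dagger$ an irreducible non-negative matrix on $V_z$. Every $|a\rangle$ is an eigenvector of it. By the Perron–Frobenius theorem, some $|\sigma\rangle$ is, up to a phase, strictly positive on all coordinates of $V_z$.

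The Dehn twist about $\alpha$ and the mapping class $-1$ fix $Z(H_\alpha)$, so they act by non-negative matrices. The twist multiplies $|\sigma\rangle$ by $\theta_\sigma$, which forces $\theta_\sigma=1$. The class $-1$ sends $|\sigma\rangle$ to $|\bar\sigma\rangle\in V_z$, which then cannot be orthogonal to $|\sigma\rangle$. Hence $\bar\sigma\cong\sigma$.

*The boson is invertible.* The object $\sigma\otimes\sigma$ centralizes $\mathcal E$ and so belongs to $\mathcal E$. Let $\chi$ be its character. The number $\langle\sigma|W_\pi(\beta)|\sigma\rangle$ is the multiplicity of $\pi$ in $\sigma\otimes\sigma$, so
$$\langle\sigma|Q_{\mathcal O}(\beta)|\sigma\rangle=\frac{|\mathcal O|}{|G|}\,\overline{\chi(\mathcal O)}.$$
By (5.1) for the 3-torus, $\mathrm{Tr}\big(Q_{\{z\}}(\alpha)Q_{\mathcal O}(\beta)\big)$ is a non-zero multiple of the number of commuting triples with first entry $z$ and second entry in $\mathcal O$. This number is positive. So $Q_{\mathcal O}(\beta)$ retains a coordinate of $V_z$, and strict positivity of $|\sigma\rangle$ gives $\chi(\mathcal O)>0$.

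The mean of $\chi$ over $G$ is $1$. The product $\prod_{h\in G}\chi(h)$ is a positive, Galois-invariant algebraic integer, so it is at least $1$. The inequality of arithmetic and geometric means forces $\chi=1$. Thus $\sigma\otimes\sigma\cong\mathbf 1$.

*The new subcategory.* Since $\theta_\sigma=1$, the object $\sigma$ generates a copy of $\mathrm{Rep}(\mathbb Z/2)$. It does not lie in $\mathcal E$, because $z\ne1$. Sending even $\pi$ to $\pi$ and odd $\pi$ to $\pi\otimes\sigma$ therefore defines a fully faithful tensor functor $\mathcal E\to\mathcal Z$.

For odd $\pi$, the twist of $\pi$ and its double braiding with $\sigma$ are both $-1$. So all twists in the image are trivial. The image is then symmetric, and it is Tannakian by [De]. ∎

We can now state the classification.

**Theorem 5.5.** For a unitary fusion category $\mathcal C$ the following are equivalent.

1. $\mathcal C$ admits non-negative wavefunctions.
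2. The spaces $V(\Sigma_g)$ have orthonormal bases in which every bordism is a scalar multiple of a non-negative tensor.
3. There is a braided equivalence $\mathcal Z(\mathcal C)\simeq\mathcal Z(\mathrm{Vec}_G)$ for some finite group $G$.

*Proof.* Theorem 4.2 shows that (1) implies (2).

Assume (2). A modular category of dimension $|G^+|^2$ that contains the Tannakian category $\mathrm{Rep}(G^+)$ is braided equivalent to $\mathcal Z(\mathrm{Vec}_{G^+}^\omega)$ for some $\omega\in H^3(G^+,U(1))$ [DGNO]. By Lemma 5.4 this applies to $\mathcal Z$. Both sides have positive dimensions, so their ribbon structures agree. Thus $Z(M)$ is the Dijkgraaf–Witten invariant [DW]:
$$Z(M)=\frac1{|G^+|}\sum_{f\colon\pi_1M\to G^+}\langle f^*\omega,[M]\rangle.$$

On the other hand, (5.1) gives $|Z(M)|=|\mathrm{Hom}(\pi_1M,G)|/|G|$. This number is the Turaev–Viro invariant of the fusion category $\mathrm{Rep}(G)\simeq\mathrm{Rep}(G^+)$, so it also equals $|\mathrm{Hom}(\pi_1M,G^+)|/|G^+|$.

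The triangle inequality for the displayed sum is therefore an equality. The trivial homomorphism contributes $1$, so every term is $1$. Each class in $H_3(G^+,\mathbb Z)$ is represented by a closed connected oriented 3-manifold. Hence $\omega$ is trivial, which proves (3).

That (3) implies (1) is known. Equivalence of the centers implies that $\mathcal C$ is Morita equivalent to $\mathrm{Vec}_G$ [ENO], and the Morita equivalence can be taken unitary [CGGH]. The two Levin–Wen states are then related by a circuit of constant depth with ancillas [LVSV]. The state of $\mathrm{Vec}_G$ is non-negative in the group basis. ∎

**Corollary 5.6.** Fix a circuit range and a site dimension. On all sufficiently large systems, no circuit with these bounds takes a ground state of the double semion model, with ancillas, to a wavefunction that is non-negative in a product basis. The same holds for the doubled Fibonacci and doubled Ising models.

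*Proof.* The double semion category has dimension $4$ and contains a twist $i$, whereas all twists of $\mathcal Z(\mathrm{Vec}_{\mathbb Z/2})$ are $\pm1$. The other two categories have objects of non-integral dimension. ∎

**Remark 5.7.** A stoquastic Hamiltonian has a non-negative ground state. So unless (3) holds, its ground space on large systems cannot be the image of the Levin–Wen ground space under a circuit of bounded range. The Hamiltonian need not be commuting, frustration-free or gapped.

**Remark 5.8.** The proof uses strict light cones. It does not cover quasi-local evolutions with tails, or wavefunctions that are only approximately non-negative. Nor does it exclude Monte Carlo schemes that avoid signs without a non-negative ground state, such as the one proposed for twisted quantum doubles in [Sh].
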